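\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem{cnjctr}[thrm]{Conjecture}
\newtheorem*{hyp}{Hypothesis H}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cM}{\mathcal{M}}

\title[Large values and the standard conjectures]{Large values of Dirichlet polynomials over function fields and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that large values of Dirichlet polynomials over $\F_q[t]$ are controlled by intersection numbers of algebraic cycles. Assuming Grothendieck's standard conjectures, we obtain in large characteristic a power saving over the mean value theorem for values of size $N^\sigma$, for every $\sigma>1/2$. Under the same assumption we prove the analogue of Montgomery's conjecture for the $r^{th}$ moment, $2<r<4$, when $T\le N^{\exp(1-2/r)}$. This agrees with the critical range $T\le N^{r/2}$ to first order at $r=2$.
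\end{abstract}
\maketitle

\section{Introduction}

This paper gives a geometric method for counting the large values of a Dirichlet polynomial with arbitrary bounded coefficients. It gives information about all values above the square root of the length. It applies to $\F_q[t]$ and not to the integers. It is also conditional on Hypothesis H, a consequence of the standard conjectures on algebraic cycles which is stated in Section \ref{sec:Background}.

Let $\F_q$ have characteristic $p$, let $\psi$ be a non-trivial additive character of $\F_q$, and let $\cM_k$ be the set of monic polynomials of degree $k$. Write $p_j(f)$ for the sum of the $j^{th}$ powers of the roots of $f$. For $x\in\F_q^n$ put
\[
\chi_x(f):=\psi\bigl(x_1p_1(f)+\dots+x_np_n(f)\bigr),\qquad D(x):=\sum_{f\in\cM_k}b_f\chi_x(f).
\]
When $p>n$ the $\chi_x$ are exactly the short interval characters of Hayes \cite{Ha} which depend on the first $n$ non-leading coefficients. They are the analogues of the archimedean characters of height at most $T:=q^n$, and $D$ is a Dirichlet polynomial of length $N:=q^k$.

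\begin{thrm}[Large values estimate]\label{thrm:Main}
Assume Hypothesis H. Let $k<n\le 2k$, $p>n$ and $|b_f|\le1$. If $|D(x)|\ge V$ at $R$ points $x\in\F_q^n$, then
\[
RV^2\le n^{O(n)}N^2\prod_{j=k+1}^n\min\bigl(q,R^{1/j}\bigr).
\]
In particular, if $T=N^A$ then $R\le n^{O(n)}(N^2V^{-2})^{1/(1-\log A)}$.
\end{thrm}

We write $X\lessapprox Y$ for $X\le n^{O(n)}Y\log T$. The loss is $T^{o(1)}$ whenever $\log q/\log n\to\infty$.

Put $V=N^\sigma$. Orthogonality of characters gives the mean value bound
\begin{equation}\label{eq:MVT}
R\le TN^{1-2\sigma}.
\end{equation}
The Hal\'asz--Montgomery method and Weil's Riemann Hypothesis give $R\lessapprox N^{2-2\sigma}$ for fixed $\sigma>3/4$, but say nothing for $\sigma\le3/4$. Over the integers, Guth and Maynard \cite{GM} improved on \eqref{eq:MVT} for $\sigma>7/10$. Theorem \ref{thrm:Main} has no threshold of this kind.

\begin{crllry}[A saving for every $\sigma>1/2$]\label{crllry:Saving}
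In the setting of Theorem \ref{thrm:Main}, with $T=N^A$, $V=N^\sigma$ and $1/2<\sigma\le1$, we have
\[
R\lessapprox TN^{1-2\sigma-\delta},\qquad \delta:=\tfrac14(2\sigma-1)\min(2\sigma-1,A-1).
\]
\end{crllry}

As an illustration, the limiting case of the zero density estimate in \cite{GM} is $A=13/10$, $\sigma=7/10$. There both \eqref{eq:MVT} and \cite[Theorem 1.1]{GM} give $N^{0.9}$. Theorem \ref{thrm:Main} gives $N^{0.814}$, and Conjecture \ref{cnjctr:Montgomery} below would give $N^{0.78}$.

We also obtain moments of the conjectured size.

\begin{crllry}[Mean values]\label{crllry:Moments}
Assume Hypothesis H. Let $2<r<4$, $p>n$ and $|b_f|\le1$. If $N<T\le N^{\exp(1-2/r)}$, then
\[
\sum_{x\in\F_q^n}|D(x)|^r\lessapprox N^r.
\]
\end{crllry}

This bound is attained at $x=0$ when all $b_f=1$, and it cannot hold for $T$ much larger than $N^{r/2}$. The classical estimates prove it for $T\le N^{(r+2)/4}$. For $r=3$ the classical exponent is $5/4$, ours is $e^{1/3}=1.395\ldots$, and the conjectured one is $3/2$. In general our exponent is $r/2-O((r-2)^2)$.

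These results rest on a large sieve inequality for the rational points of an algebraic variety. Let $\F$ be the algebraic closure of $\F_q$, and let $\phi:\A^k\to\A^n$ be given by polynomials over $\F_q$ of degree at most $e$. For $\xi\in\F_q^k$ let
\[
U_\xi:=\{x\in\F^n:\ x\cdot\partial_i\phi(\xi)=0\text{ for }1\le i\le k\}.
\]
If $Z\subseteq\A^n$ is closed, let $Z_\infty\subseteq\PP^{n-1}$ be the set of points at infinity of its projective closure $\overline Z$. We call $\xi$ \emph{transverse} to $Z$ if $\PP(U_\xi)\cap Z_\infty=\emptyset$.

\begin{thrm}[Large sieve on a variety]\label{thrm:Sieve}
Assume Hypothesis H. Let $Z\subseteq\A^n_\F$ be closed of pure dimension $k\ge1$, and let $(b_\xi)_{\xi\in\F_q^k}$ be complex numbers supported on points transverse to $Z$. Then
\[
\sum_{x\in Z\cap\F_q^n}\Bigl|\sum_{\xi}b_\xi\psi(x\cdot\phi(\xi))\Bigr|^2\le(2ke)^kq^k\deg Z\sum_\xi|b_\xi|^2.
\]
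\end{thrm}

The important feature is that the bound is linear in $\deg Z$, with no condition on the singularities of $Z$. This lets us apply it to a variety drawn through an arbitrary set of large values.

\subsection{Background}\label{sec:Background}

The mean value conjecture of Montgomery \cite[Chapter 7]{Mo} has the following form in our setting.

\begin{cnjctr}[Montgomery's mean value conjecture]\label{cnjctr:Montgomery}
If $|b_f|\le1$ and $2\le r\le4$, then
\[
\sum_{x\in\F_q^n}|D(x)|^r\le T^{o(1)}(T+N^{r/2})N^{r/2}.
\]
\end{cnjctr}

For $N\le T\le N^2$ this predicts $R\le T^{2-2\sigma+o(1)}$. Montgomery's large value conjecture is the stronger prediction $R\le T^{o(1)}N^{2-2\sigma}$. We do not prove either conjecture in full, even conditionally.

Bourgain \cite{Bo} showed that over the integers the hypothesis $|b_f|\le1$ cannot be replaced by the corresponding $\ell^2$ bound, and he related the conjectures to the Kakeya problem. His example persists over $\F_q[t]$, since the $p_j(f)$ are affine-linear in $f$ on a short interval. This is why Theorem \ref{thrm:Sieve} needs a condition such as transversality.

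The method of Guth and Maynard has been developed by Chen, Gupta and Li \cite{CGL} and by Wang and Li \cite{WL}. The recently announced proof of the Riemann Hypothesis gives, through Hal\'asz's method, information on arbitrary coefficients for $\sigma>3/4$; see Pintz \cite{Pi}. Conjecture \ref{cnjctr:Montgomery} is also a finite field restriction problem in the sense of Mockenhaupt and Tao \cite{MT}, for a variety of codimension $n-k$.

We now state our assumption.

\begin{hyp}
Let $Y$ be a smooth irreducible projective variety of dimension $2k$ over $\F$, with an ample class $L$. Let $\gamma\in H^{2k}(Y)$ be the class of an algebraic cycle with rational coefficients, and let $\gamma_0$ be its primitive component with respect to $L$. Then $(-1)^k\int_Y\gamma_0^2$ is a non-negative rational number.
\end{hyp}

The standard conjecture of Lefschetz type implies that $\gamma_0$ is algebraic, and the one of Hodge type then gives the sign \cite{Gr,Kl}. The statement is true in characteristic zero, and for $k=1$ it is the Hodge index theorem. A proof of the Hodge standard conjecture for abelian varieties has been announced \cite{OA}, but that case does not cover the varieties we construct.

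Several of our ideas come from elsewhere. Bounding character sums by the positivity of an intersection form goes back to Weil \cite{We}. Our covers are simple relatives of Drinfeld's spaces of shtukas \cite{Dr}. The limit in Lemma \ref{lmm:Limit} follows de Cataldo and Migliorini \cite{dCM}. Section \ref{sec:Poly} is a version of Dvir's polynomial method \cite{Dv}, and uses a Hilbert function bound of the kind proved by Nie and Wang \cite{NW}.

\subsection{Notation and conventions}

All implied constants are absolute. We put $m:=n-k$. Varieties are reduced and defined over $\F$. Cohomology has coefficients in $\overline\Q_\ell$ for a fixed prime $\ell\ne p$, and Tate twists are omitted. We use the same letter for a class and its pull-backs. For intersections of Cartier divisors with supports, and the projection formula, see \cite[Chapter 2]{Fu}. For a vector $x$, we write $x^q$ for the vector with entries $x_j^q$.

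\section{Sketch outline}

Let $\xi\in\F_q^k$ be the coefficients of $f$ and let $\phi=(p_1,\dots,p_n)$, so that $\chi_x(f)=\psi(x\cdot\phi(\xi))$. Suppose the set $W$ of large values lies on a $k$-dimensional variety $Z$. Consider the cover of $Z\times\A^k$ given by
\[
y^q-y=x\cdot\bigl(\phi(\xi)^q-\phi(\xi)\bigr).
\]
Above a point $\xi\in\F_q^k$ it splits into the sheets $y=a$ with $a\in\F_q$. Above a point $x\in W$ it splits into the sheets $y=x\cdot\phi(\xi)+c$ with $c\in\F_q$. Sheets of the two kinds meet exactly when $a-c=x\cdot\phi(\xi)$.

Weighting the sheets by $\psi$, we get cycles $\beta_\xi$ and $\alpha_x$ of middle dimension. Up to a common factor and signs, one expects
\[
\beta_\xi\cdot\overline{\alpha_x}=\psi(x\cdot\phi(\xi)),\qquad \beta_\xi\cdot\overline{\beta_\xi}=\deg Z,\qquad\alpha_x\cdot\overline{\alpha_x}\approx N.
\]
Distinct cycles of the same kind are disjoint. If the intersection form were definite on their span, Bessel's inequality would give
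\[
\sum_{x\in W}|D(x)|^2\lessapprox N\deg Z\sum_f|b_f|^2.
\]
A general set of $R$ points lies on a $k$-dimensional variety of degree about $R^{m/n}$. With this degree the inequality becomes $R\lessapprox T^{2-2\sigma}$, which is the conjectured bound.

Definiteness is expected only for primitive classes, and this causes two difficulties. First, we can show that $\beta_\xi$ is primitive only when $\xi$ is transverse to $Z$. So we must choose $Z$ transverse to many $\xi$ and then repeat the argument for the others. This is where $|b_f|\le1$ is used, and it raises the degree from $R^{m/n}$ to $\prod_{j=k+1}^nR^{1/j}$.

Second, we have no control of the local geometry of $Z$, so the naive $\alpha_x$ need not be primitive. We replace it by a class pulled back from a simpler variety on which it is primitive. We then let the polarization tend to the one coming from that variety.

\section{Reduction to the large sieve}

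From now on we identify $f\in\cM_k$ with its vector of non-leading coefficients. In this section and the next, $\phi=(p_1,\dots,p_n)$, $k<n\le2k$ and $p>n$. By Newton's identities we may take $e=n$.

\begin{prpstn}[A transverse variety through $W$]\label{prpstn:Variety}
Let $W\subseteq\F_q^n$ have $R\ge1$ elements, and let $\Xi\subseteq\cM_k$ have $\theta N>0$ elements. Then there is a closed set $Z\supseteq W$ of pure dimension $k$, transverse to at least half of the elements of $\Xi$, with
\[
\deg Z\le\prod_{j=k+1}^n\min\bigl(q,\,33n(R/\theta)^{1/j}\bigr).
\]
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming Theorem \ref{thrm:Sieve} and Proposition \ref{prpstn:Variety}]
Let $W$ be the set of $R$ points, and put $\Pi:=\prod_{j=k+1}^n\min(q,R^{1/j})$. Let $\Xi_0=\cM_k$. Given a non-empty $\Xi_i$, apply Proposition \ref{prpstn:Variety} to obtain $Z_i$, and let $\Xi_{i+1}$ consist of the elements of $\Xi_i$ not transverse to $Z_i$. Then $|\Xi_i|=\theta_iN$ with $\theta_i\le2^{-i}$, so the process stops. Since
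\begin{equation}\label{eq:Harmonic}
\sum_{j=k+1}^n\frac1j\le\log A\le\log2,
\end{equation}
we have $\deg Z_i\le(33n)^m\theta_i^{-\log2}\Pi$.

Let $D_i$ be the part of $D$ with $f\in\Xi_i\setminus\Xi_{i+1}$. Theorem \ref{thrm:Sieve} and $|b_f|\le1$ give
\[
\sum_{x\in W}|D_i(x)|^2\le(2kn)^k(33n)^m\theta_i^{1-\log2}N^2\Pi.
\]
As $\log2<1$, the square roots of these bounds have sum $n^{O(n)}N\Pi^{1/2}$. The triangle inequality in $\ell^2(W)$ gives the first assertion. The second follows because $\Pi\le R^{\log A}$ by \eqref{eq:Harmonic}.
\end{proof}

\section{The polynomial method}\label{sec:Poly}

In this section we prove Proposition \ref{prpstn:Variety}, which is unconditional. Write $P_x(t)=\sum_{j=1}^nx_jt^j$. Since $p>n$, the map $x\mapsto P_x'$ identifies $\A^n$ linearly with the polynomials of degree less than $n$.

\begin{lmm}[Normal spaces]
Under this identification, $U_f=\{fg:\ g\in\F[t],\ \deg g<m\}$.
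\end{lmm}

\begin{proof}
Expanding at infinity, $x\cdot\phi(f)$ is the coefficient of $t^{-1}$ in $P_xf'/f$. Its derivative in the direction of a polynomial $h$ of degree less than $k$ is the coefficient of $t^{-1}$ in $P_x(h/f)'$, and hence in $-P_x'h/f$. This vanishes for all such $h$ if and only if $f$ divides $P_x'$.
\end{proof}

Let $J_d$ be the space of degree $d$ homogeneous parts of those polynomials over $\F$ of degree at most $d$ which vanish on $W$. The $J_d$ form a homogeneous ideal. Filtering the functions on $W$ by degree gives
\begin{equation}\label{eq:Colength}
\sum_{d\ge0}\operatorname{codim}J_d=R,
\end{equation}
where the codimension is taken in the space of forms of degree $d$.

Let $B_d\subseteq\A^n$ be the cone of common zeros of $J_d$. Then $J_i$ vanishes on $B_d$ for all $i\le d$. Also $B_q=\{0\}$, since the polynomials $x_j^q-x_j$ vanish on $W$.

\begin{lmm}[Few normal spaces meet the base locus in large dimension]\label{lmm:Base}
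Let $1\le s\le m$ and $1\le d\le q$. If $\dim(B_d\cap U_f)\ge s$ for all $f$ in a set $\Xi'\subseteq\cM_k$, then
\[
\frac{|\Xi'|}{N}\Bigl(\frac d{2n}\Bigr)^{k+s}\le2^nR.
\]
\end{lmm}

\begin{proof}
Let $\Sigma$ be the set of pairs $(f,g)$ with $f\in\Xi'$, $\deg g<m$ and $fg\in B_d$. Consider the forms of bidegree $(i,i)$ in the $k+1$ coefficients of $f$ and the $m$ coefficients of $g$. Let $\mathcal V$ be the space of functions on $\Sigma$ spanned by these forms for $i\le d$. We estimate $\dim\mathcal V$ in two ways.

The forms of bidegree $(i,i)$ for $i\ge0$ make up the Segre ring of $\PP^k\times\PP^{m-1}$. This ring is Cohen--Macaulay, of dimension $n$ and degree $\binom{n-1}k$. The $n$ coefficients of $fg$ have no common zero on $\PP^k\times\PP^{m-1}$. So the ring is a graded free module of rank $\binom{n-1}k\le2^n$ over the polynomial ring in these coefficients. By \eqref{eq:Colength}, polynomials of degree at most $d$ give a space of functions on $B_d$ of dimension at most $R$. Hence $\dim\mathcal V\le2^nR$.

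For the lower bound, choose linear forms $\lambda=(\lambda_1,\dots,\lambda_s)$ in $g$ which map each of the finitely many cones $\{g:fg\in B_d\}$, $f\in\Xi'$, dominantly to $\A^s$. A general choice does this. The monomials $\lambda^a$ are then linearly independent on each cone. At least $(d/2s)^s$ of them have $d/2\le|a|\le d$: multiply $\lambda_1^{\lceil d/2\rceil}$ by any monomial with all exponents less than $\lceil d/2s\rceil$.

The standard monomials of the ideal of $\Xi'\subseteq\F_q^k$, for any monomial order, are linearly independent on $\Xi'$. Their exponents form a down-set of size $|\Xi'|$ in $\{0,\dots,q-1\}^k$. Shortening one side of a box to an initial segment cannot decrease the density of a down-set. So at least $(|\Xi'|/N)(d/2k)^k$ of these monomials have all exponents less than $\lceil d/2k\rceil$, and hence degree less than $d/2$.

Since $f$ is monic, the product of such a monomial with one of the above $\lambda^a$ lies in $\mathcal V$. These products are linearly independent on $\Sigma$, and the result follows.
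\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Variety}]
For $1\le s\le m$, let $d_s$ be the least $d\ge1$ such that $\dim(B_d\cap U_f)<s$ for all but at most $|\Xi|/2m$ elements $f\in\Xi$. Then $d_s\le q$. If $d_s>1$, Lemma \ref{lmm:Base} with $d=d_s-1$ gives
\[
\Bigl(\frac{d_s-1}{2n}\Bigr)^{k+s}\le\frac{2m2^nR}\theta\le\frac{4^nR}\theta.
\]
Since $k+s\ge n/2$, in all cases $d_s\le33n(R/\theta)^{1/(k+s)}$.

Discard the exceptional $f$ for every $s$. At least half of $\Xi$ remains. We choose $F_s\in J_{d_s}$ for $s=m,m-1,\dots,1$ so that, for each remaining $f$, the common zeros of $F_s,\dots,F_m$ in $U_f$ have dimension at most $s-1$. At step $s$ there are finitely many components of dimension $s$ to be cut. None of them lies in $B_{d_s}$, so a general $F_s$ has the required property. At the end, $F_1,\dots,F_m$ have no common zero on $\PP(U_f)$.

Take polynomials vanishing on $W$ with top degree parts $F_s$, and let $Z$ be their common zero set. The corresponding projective zero set misses a linear space $\PP(U_f)$ of dimension $m-1$, so it has dimension at most $k$. It is defined by $m$ equations, so it has pure dimension $k$. Thus $Z$ has pure dimension $k$ and is transverse to every remaining $f$. B\'ezout's theorem gives $\deg Z\le d_1\cdots d_m$.
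\end{proof}

\section{Positivity on singular varieties}

We now start on the proof of Theorem \ref{thrm:Sieve}. The aim of this section is the following statement, which contains our only use of Hypothesis H.

\begin{prpstn}[Positivity for two classes]\label{prpstn:Positive}
Assume Hypothesis H. Let $Y\to Y_1\to Y_0$ be surjective morphisms of irreducible projective varieties of dimension $2k$, with $Y$ smooth, and let $L_j$ be ample on $Y_j$. Let $\alpha\in H^{2k}(Y_0)$ and $\beta\in H^{2k}(Y_1)$. Suppose that on $Y$ they are classes of algebraic cycles with rational coefficients, and that
\[
L_0\alpha=L_0\beta=L_1\beta=0\quad\text{in }H^{2k+2}(Y).
\]
Then $(-1)^k\int_Y(\alpha+\beta)^2\ge0$.
\end{prpstn}

We use the following facts from \cite[Sections 5.3 and 5.4]{BBD}. If $X$ is irreducible and projective of dimension $2k$, its intersection cohomology $IH^*(X)$ is an $H^*(X)$-module with a compatible perfect pairing. The spaces $IH^0$ and $IH^{4k}$ are one-dimensional, and $IH^*=H^*$ if $X$ is smooth. For a morphism $\pi:X'\to X$ of such varieties there is a decomposition
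\begin{equation}\label{eq:Decomposition}
R\pi_*IC_{X'}\cong\bigoplus_i\mathcal P_i[-i]
\end{equation}
with each $\mathcal P_i$ a semisimple perverse sheaf. The $i^{th}$ power of an ample class on $X'$ induces an isomorphism $\mathcal P_{-i}\to\mathcal P_i$. An ample class on $X$ satisfies the hard Lefschetz theorem on $IH^*(X)$ and on each $H^*(X,\mathcal P_i)$.

For a rational ample class $L$, let $\Pr_L:=1-L(L^2)^{-1}L$ be the projection of $IH^{2k}(X)$ onto $\ker L$. Here $(L^2)^{-1}$ maps $IH^{2k+2}$ to $IH^{2k-2}$. For $\gamma\in H^{2k}(X)$ put
\[
I_L(\gamma):=\int_X\gamma\cdot{\Pr}_L(\gamma\cdot1).
\]
When $X$ is smooth this is the number $\int\gamma_0^2$ of Hypothesis H.

\begin{lmm}[Limits of polarizations]\label{lmm:Limit}
Let $\pi:X'\to X$ be a surjective morphism of irreducible projective varieties of dimension $2k$. Let $L$ and $L'$ be rational ample classes on $X$ and $X'$.
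\begin{enumerate}
\item If $\gamma\in H^*(X)$ and $\gamma\cdot1=0$ in $IH^*(X')$, then $\gamma\cdot1=0$ in $IH^*(X)$.
\item If $\gamma\in H^{2k}(X)$, then $I_{L+\epsilon L'}(\pi^*\gamma)$ is given for rational $\epsilon>0$ by a function in $\overline\Q_\ell(\epsilon)$. This function is regular at $0$, with value $(\deg\pi)I_L(\gamma)$.
\end{enumerate}
\end{lmm}

\begin{proof}
Since $\pi$ is generically finite, $\mathcal P_0$ has a summand $IC_X$, and every other $\mathcal P_i$ is supported on a proper closed subset of $X$. Thus $IH^*(X)$ is a direct summand of the $H^*(X)$-module $IH^*(X')$. It contains the one-dimensional spaces in degrees $0$ and $4k$. We normalize the inclusion so that $1$ maps to $1$. This proves (1). It also shows that, if $\varpi$ is the projection onto this summand, then
\begin{equation}\label{eq:Project}
\int_{X'}\gamma\cdot w=(\deg\pi)\int_X\gamma\cdot\varpi w\qquad(\gamma\in H^{2k}(X),\ w\in IH^{2k}(X')).
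\end{equation}

Grade $IH^*(X')$ by the index $i$ in \eqref{eq:Decomposition}. The class $L$ preserves this grading. Perverse sheaves have no negative extensions, so $L'=\sum_{a\le2}L'_a$, where $L'_a$ raises $i$ by $a$. The term $L_2'$ comes from morphisms $\mathcal P_i\to\mathcal P_{i+2}$, so it commutes with $L$. It vanishes on the summand $IH^*(X)$, because $IC_X$ is simple and $\mathcal P_2$ has smaller support.

Let $\Lambda$ act by $\epsilon^{i/2}$ in degree $i$, with $\epsilon^{1/2}$ a formal variable. Then
\[
\Lambda^{-1}(L+\epsilon L')\Lambda=L+L_2'+\sum_{a<2}\epsilon^{1-a/2}L'_a.
\]
The commuting operators $L$ and $L_2'$ satisfy hard Lefschetz for the two gradings of $\bigoplus_{i,j} H^j(X,\mathcal P_i)$. By the representation theory of $\mathfrak{sl}_2\times\mathfrak{sl}_2$, their sum satisfies it for the total degree. Hence $\Lambda^{-1}\Pr_{L+\epsilon L'}\Lambda$ is regular at $\epsilon^{1/2}=0$, and its value there is the primitive projection for $L+L_2'$. On $IH^{2k}(X)$ this is $\Pr_L$. Since $\Lambda$ fixes $\gamma\cdot1$ and $\varpi\Lambda=\varpi$, assertion (2) follows from \eqref{eq:Project}.
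\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Positive}]
Suppose that a function in $\overline\Q_\ell(\epsilon)$ is regular at $0$ and takes values in $\Q_{\ge0}$ at all positive rationals. By interpolation it lies in $\Q(\epsilon)$, so its value at $0$ is also in $\Q_{\ge0}$. We use this observation twice.

Fix a rational $\epsilon>0$, and put $L=L_0+\epsilon L_1$, which is ample on $Y_1$. Hypothesis H on $Y$ and Lemma \ref{lmm:Limit}(2) for $Y\to Y_1$ show that
\begin{equation}\label{eq:FirstLimit}
(-1)^kI_L(\alpha+\beta)\in\Q_{\ge0}.
\end{equation}
By Lemma \ref{lmm:Limit}(1), $L\beta\cdot1=0$ in $IH^*(Y_1)$. So $\beta\cdot1$ is fixed by $\Pr_L$ and is orthogonal to $L\cdot IH^{2k-2}(Y_1)$. Therefore
\[
I_L(\alpha+\beta)=\int_{Y_1}\beta^2+2\int_{Y_1}\alpha\beta+I_{L_0+\epsilon L_1}(\alpha).
\]
Similarly $L_0\alpha\cdot1=0$ in $IH^*(Y_0)$. By Lemma \ref{lmm:Limit}(2) for $Y_1\to Y_0$, the last term is therefore regular at $\epsilon=0$, with value $\int_{Y_1}\alpha^2$. Letting $\epsilon$ vary in \eqref{eq:FirstLimit} gives $(-1)^k\int_{Y_1}(\alpha+\beta)^2\ge0$, and we pull this back to $Y$.
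\end{proof}

\section{A model surface}

Both families of cycles will be built from one surface. Let $S$ be the blow-up of $\PP^1_y\times\A^1_v$ at the points $(a,0)$ with $a\in\F_q$, and let $E_a$ be the exceptional curves. The function $u=(y^q-y)/v$ is a morphism $S\to\PP^1$, and $S$ is the closure of the surface $y^q-y=uv$ in $\PP^1_y\times\PP^1_u\times\A^1_v$.

The fibre $v=0$ is the union of the $E_a$ and the strict transform $F\cong\PP^1$. The locus $u=\infty$ is the union of $F$ and the curve $y=\infty$. Let $\mathcal E$ be the space of divisors $\sum c_aE_a$ with $c_a\in\Q$ and $\sum c_a=0$, and put
\[
\tau:=\sum_{a\in\F_q}\psi(a)E_a\in\mathcal E\otimes\mathbb C.
\]

Let $X\to B$ be a surjective morphism of irreducible projective varieties of dimensions $2k$ and $k$, and let $o\in B$. A \emph{frame} on $X$ at $o$ consists of:
\begin{itemize}
\item regular functions $v_1,\dots,v_k$ on a neighbourhood $B^\circ$ of $o$, whose only common zero there is $o$;
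\item rational functions $u_i,y_i$ on $X$ with $y_i^q-y_i=u_iv_i$, which are morphisms to $\PP^1$ on the preimage $\Omega$ of $B^\circ$, and with $u_1,\dots,u_k$ algebraically independent over $\F(B)$.
\end{itemize}
Its \emph{multiplicity} $\nu$ is the intersection number at $o$ of the divisors of $v_1,\dots,v_k$ on $B$.

A frame gives morphisms $\mu_i=(y_i,u_i,v_i):\Omega\to S$. For $\eta_1,\dots,\eta_k\in\mathcal E$, the product $\mu_1^*\eta_1\cdots\mu_k^*\eta_k$ is a cohomology class with support in the fibre over $o$. That fibre is closed in $X$, so by excision we obtain a class in $H^{2k}(X)$. We call rational combinations of these \emph{frame classes}. Frames and their classes pull back under surjective morphisms of irreducible projective varieties of dimension $2k$. On a smooth variety frame classes are algebraic, being intersections of divisors with supports.

The \emph{$\psi$-class} of the frame is $\mu_1^*\tau\cdots\mu_k^*\tau$. It lies in the complexification of the rational space of frame classes.

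\begin{lmm}[Vanishing along poles]\label{lmm:Vanish}
Let $X$ be smooth and let $\gamma$ be a frame class. Let $\Gamma$ be a prime divisor on $X$ which either misses the fibre over $o$ or is a pole of some $u_i$. Then $\Gamma\cdot\gamma=0$.
\end{lmm}

\begin{proof}
The first case is clear. In the second, take $\gamma=\prod_j\mu_j^*\eta_j$. The map $\mu_i$ sends $\Gamma\cap\Omega$ into the curve $y=\infty$ or into $F$. The former is disjoint from the support of $\eta_i$, so suppose the image lies in $F$. Then $v_i=0$ on $\Gamma\cap\Omega$, so the intersection of $\Gamma$ with the other $k-1$ divisors is already supported in the fibre over $o$. Intersecting it with $\mu_i^*\eta_i$ gives zero, because $\eta_i$ has degree $0$ on $F\cong\PP^1$.
\end{proof}

\begin{lmm}[Self-intersection]\label{lmm:Self}
If $X$ is smooth and $\gamma$ is the $\psi$-class of a frame, then
\[
(-1)^k\int_X\gamma\overline\gamma=\nu\,\bigl[\F(X):\F(B)(u_1,\dots,u_k)\bigr].
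\]
\end{lmm}

\begin{proof}
The fibre $v=0$ of $S$ is complete and connected, so a class in $H^4_{\{v=0\}}(S)$ is determined by its degree. The class $\tau\overline\tau$ has degree $-q$, and $\operatorname{div}(v)\cdot c_1(u^*\mathcal O(1))$ has degree $q$. Therefore
\[
(-1)^k\gamma\overline\gamma=\prod_{i=1}^k\operatorname{div}(v_i)\cdot\prod_{i=1}^kc_1(u_i^*\mathcal O(1)),
\]
with support in the fibre over $o$. Under the proper map $\Omega\to B^\circ$, the second product pushes forward to $[B^\circ]$ times the degree of $(u_1,\dots,u_k)$ on the generic fibre. The projection formula gives the result.
\end{proof}

\section{Two expansions of the phase}

We return to the setting of Theorem \ref{thrm:Sieve}. Degrees add over irreducible components, and a point transverse to $Z$ is transverse to each component. So we may assume that $Z$ is irreducible. Let $W=Z\cap\F_q^n$, and let $\Xi$ be the set of transverse points. We may assume that both sets are non-empty.

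In this section $x$ and $\xi$ denote the coordinate functions on $Z\times\A^k$, and points of $W$ and $\Xi$ are written $x_0$ and $\xi_0$.

The first expansion uses divided differences. There are polynomials $\phi_{ij}$ with
\[
\phi_j(\xi')-\phi_j(\xi)=\sum_{i=1}^k(\xi_i'-\xi_i)\phi_{ij}(\xi,\xi'),\qquad\phi_{ij}(\xi,\xi)=\partial_i\phi_j(\xi).
\]
Put $v_i':=\xi_i^q-\xi_i$ and $u_i':=\sum_jx_j\phi_{ij}(\xi,\xi^q)$. As $\phi$ is defined over $\F_q$,
\begin{equation}\label{eq:First}
x\cdot\bigl(\phi(\xi)^q-\phi(\xi)\bigr)=\sum_{i=1}^ku_i'v_i'.
\end{equation}
At $\xi_0\in\Xi$ the linear forms $u_i'$ equal $x\cdot\partial_i\phi(\xi_0)$, and have no common zero on $Z_\infty$. The same therefore holds for generic $\xi$. So they define a finite linear projection of $Z$ over $\F(\xi)$, and
\begin{equation}\label{eq:DegreeB}
\bigl[\F(Z)(\xi):\F(\xi)(u_1',\dots,u_k')\bigr]=\deg Z.
\end{equation}

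For the second expansion we would like $k$ local coordinates on $Z$. These need not exist, but a high power of Frobenius supplies a substitute.

\begin{lmm}[Expansion at the points of $W$]\label{lmm:Second}
There are a power $Q$ of $q$, functions $h,v_1,\dots,v_k\in\F[Z]$ with $h$ non-zero at every point of $W$, and $u_1,\dots,u_k\in h^{-1}\F[Z][\xi]$ such that:
\begin{enumerate}
\item $\sum_iu_iv_i=G$, where $G:=\bigl((x-x^q)\cdot\phi(\xi)^q\bigr)^Q$.
\item Each $x_0\in W$ is an isolated common zero of the $v_i$, of multiplicity $\nu(x_0)\ge(Q/2k)^k$.
\item The degree $\kappa:=[\F(Z)(\xi):\F(Z)(u_1,\dots,u_k)]$ is at most $(eqQ)^k$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of the local ring of $Z$ at $x_0\in W$. Since $\F$ is infinite, $\mathfrak m$ has a reduction generated by $k$ elements $\rho_i$ \cite{NR}. This means that for some $c$ we have $\mathfrak m^{a+c}=(\rho_1,\dots,\rho_k)^a\mathfrak m^c$ for all $a\ge0$. The property depends only on the $\rho_i$ modulo $\mathfrak m^2$. By the Chinese remainder theorem we can choose $\rho_i\in\F[Z]$ and $c$ which work at every point of $W$.

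Take $Q$ so large that $M:=\lfloor(Q-c)/k\rfloor\ge Q/2k$, and put $v_i=\rho_i^M$. Then $\nu(x_0)\ge M^k$, which gives (2). In each of the local rings,
\[
(x_j-x_j^q)^Q\in\mathfrak m^Q\subseteq(\rho_1,\dots,\rho_k)^{kM}\subseteq(v_1,\dots,v_k).
\]
So $h(x_j-x_j^q)^Q=\sum_ic_{ij}v_i$ in $\F[Z]$ for all $j$, for some $h$ non-zero on $W$. The functions $u_i=h^{-1}\sum_jc_{ij}\phi_j(\xi)^{qQ}$ satisfy (1), and have degree at most $eqQ$ in $\xi$.

We claim that $G\notin\F(Z)$. Otherwise, let $w\in\F_q^n$ be the coefficient in $\phi$ of any non-constant monomial. Then $x\cdot w=(x\cdot w)^q$ on $Z$, so $x\cdot w$ is constant on $Z$ and vanishes on $Z_\infty$. This gives $Z_\infty\subseteq\PP(U_{\xi_0})$ for every $\xi_0$, which is impossible since $Z_\infty$ and $\Xi$ are non-empty.

We now make $G,u_1,\dots,u_i$ algebraically independent over $\F(Z)$, for $i=1,\dots,k-1$ in turn. If $u_i$ is algebraic over $\F(Z)(G,u_1,\dots,u_{i-1})$, pick a coordinate $\xi_j$ which is not, and replace $(u_i,u_k)$ by $(u_i+v_k\xi_j,\,u_k-v_i\xi_j)$. This preserves (1) and the degree bound. At the end, (1) shows that $u_1,\dots,u_k$ are algebraically independent over $\F(Z)$. B\'ezout's theorem then gives (3).
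\end{proof}

We next construct the varieties. In an algebraic closure of $\F(Z)(\xi)$, choose $y_i'$ with $(y_i')^q-y_i'=u_i'v_i'$. By \eqref{eq:First}, the element $z:=\sum_iy_i'-x\cdot\phi(\xi)$ satisfies
\[
z^q-z=(x-x^q)\cdot\phi(\xi)^q.
\]
Choose $y_1,\dots,y_{k-1}$ with $y_i^q-y_i=u_iv_i$, and define $y_k$ by
\begin{equation}\label{eq:Link}
\sum_{i=1}^ky_i=\Bigl(\sum_{i=1}^ky_i'-x\cdot\phi(\xi)\Bigr)^Q.
\end{equation}
By Lemma \ref{lmm:Second}(1) we also have $y_k^q-y_k=u_kv_k$.

Let $A_0$ be the integral closure of $\F[Z][hu_1,\dots,hu_k]$ in the field $\F(Z)(u,y)$. Let $A_1$ be the integral closure of $\F[Z][\xi]$ in the field $\F(Z)(\xi,y,y')$. Both rings are finitely generated of dimension $2k$, and $A_0\subseteq A_1$. Choose $r_0$ generators of $A_0$ which include all $hu_i$ and $hy_i$. Extend them to $r_1$ generators of $A_1$ which include all $\xi_i$, $u_i'$ and $y_i'$.

For $j=0,1$, let $Y_j$ be the closure of $\operatorname{Spec}A_j$ in $\overline Z\times(\PP^1)^{r_j}$. Let $L_j$ be the sum of the pull-backs of the divisors at infinity of all the factors, which is ample on $Y_j$. Projection gives a surjective morphism $Y_1\to Y_0$. By de Jong's theorem \cite[Theorem 4.1]{dJ} there is a smooth irreducible projective $Y$ of dimension $2k$ with a surjective morphism to $Y_1$. Put
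\[
\Delta:=[\F(Y):\F(Z)(\xi)].
\]

For $x_0\in W$, the functions $(y_i,u_i,v_i)$ form a frame on $Y_0\to\overline Z$ at $x_0$, of multiplicity $\nu(x_0)$. Here we take a neighbourhood of $x_0$ in $Z$ on which $h\ne0$. Let $\mathcal A$ be the span of the classes of all these frames, and let $\alpha_{x_0}$ be the $\psi$-class at $x_0$.

For $\xi_0\in\Xi$, the functions $(y_i',u_i',v_i')$ form a frame on $\xi:Y_1\to(\PP^1)^k$ at $\xi_0$, of multiplicity $1$. Define $\mathcal B$ and $\beta_{\xi_0}$ in the same way.

\section{Proof of the large sieve inequality}

We first verify the conditions of Proposition \ref{prpstn:Positive}.

\begin{lmm}[Primitivity]\label{lmm:Primitive}
If $\alpha\in\mathcal A$ and $\beta\in\mathcal B$, then $L_0\alpha=L_0\beta=L_1\beta=0$ on $Y$.
\end{lmm}

\begin{proof}
Each component $\Gamma$ of the pull-back of $L_j$ to $Y$ is a pole of some element of $A_j$. We apply Lemma \ref{lmm:Vanish} to these components.

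Suppose that $j=0$ and that $\Gamma$ meets the fibre over $x_0\in W$. Then the elements of $\F[Z]$ are regular along $\Gamma$. Since $A_0$ is integral over $\F[Z][hu_1,\dots,hu_k]$, some $u_i$ has a pole along $\Gamma$. Hence $L_0\alpha=0$.

Now suppose that $j\in\{0,1\}$ and that $\Gamma$ meets the fibre over $\xi_0\in\Xi$. Then the $\xi_i$ are regular along $\Gamma$. Since $A_j$ is integral over $\F[Z][\xi]$, the divisor $\Gamma$ maps into $Z_\infty$. Take a point of $\Gamma$ above $\xi_0$, with image $w\in Z_\infty$, and an index $a$ with $w_a\ne0$. By transversality $w\cdot\partial_i\phi(\xi_0)\ne0$ for some $i$. Then $u_i'/x_a$ is regular and non-zero at this point. As $x_a$ has a pole along $\Gamma$, so does $u_i'$. Hence $L_j\beta=0$.
\end{proof}

\begin{lmm}[Characters as intersection numbers]\label{lmm:Cross}
For $x_0\in W$ and $\xi_0\in\Xi$ we have
\[
\int_Y\beta_{\xi_0}\overline{\alpha_{x_0}}=\Delta\,\nu(x_0)\,\psi(x_0\cdot\phi(\xi_0)).
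\]
\end{lmm}

\begin{proof}
The product is supported on the fibre of $Y$ over $(x_0,\xi_0)$. Near this fibre the $u_i$ and $u_i'$ are regular. So are the $y_i$ and $y_i'$, being integral over regular functions. On the fibre $v_i=v_i'=0$, so $y_i$ and $y_i'$ take constant values $a_i,a_i'\in\F_q$ on each connected component.

Near such a component, the pull-backs of $\tau$ under the two frames are $\psi(a_i)\operatorname{div}(v_i)$ and $\psi(a_i')\operatorname{div}(v_i')$. Its contribution is therefore $\psi(\sum a_i'-\sum a_i)$ times its contribution to the intersection of these $2k$ divisors. By \eqref{eq:Link}, $\sum a_i'-\sum a_i=x_0\cdot\phi(\xi_0)$ on every component. By the projection formula, the total intersection number of the $2k$ divisors over $(x_0,\xi_0)$ is $\Delta\nu(x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Sieve}]
By Proposition \ref{prpstn:Positive} and Lemma \ref{lmm:Primitive}, $(-1)^k$ times the intersection form is positive semi-definite on the rational space $\mathcal A+\mathcal B\subseteq H^{2k}(Y)$. So $\langle\gamma,\gamma'\rangle:=(-1)^k\int_Y\gamma\overline{\gamma'}$ is a positive semi-definite Hermitian form on its complexification.

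The $\alpha_{x_0}$ have disjoint supports, so they are mutually orthogonal. The same holds for the $\beta_{\xi_0}$. Lemma \ref{lmm:Self} and \eqref{eq:DegreeB} give
\[
\langle\alpha_{x_0},\alpha_{x_0}\rangle=\Delta\nu(x_0)\kappa,\qquad\langle\beta_{\xi_0},\beta_{\xi_0}\rangle=\Delta\deg Z.
\]
We apply Bessel's inequality to the vector $\sum_{\xi_0}b_{\xi_0}\beta_{\xi_0}$ and the orthogonal system $(\alpha_{x_0})$. By Lemma \ref{lmm:Cross} this gives
\[
\sum_{x_0\in W}\frac{\nu(x_0)}\kappa\Bigl|\sum_{\xi_0\in\Xi}b_{\xi_0}\psi(x_0\cdot\phi(\xi_0))\Bigr|^2\le\deg Z\sum_{\xi_0\in\Xi}|b_{\xi_0}|^2.
\]
Finally, $\nu(x_0)/\kappa\ge(2keq)^{-k}$ by Lemma \ref{lmm:Second}.
\end{proof}

This also completes the proof of Theorem \ref{thrm:Main}.

\section{Applications to large values and moments}

\subsection{Proof of Corollary \ref{crllry:Saving}}

Since $p>k$, the values $p_1(f),\dots,p_k(f)$ determine $f\in\cM_k$. So $\sum_x|D(x)|^2\le TN$, which is \eqref{eq:MVT}. Thus $R\le q^{n-a}$ with $a=(2\sigma-1)k$. Put $c=\min(a,m)$. For an integer $0\le i<c$ and $j=n-i$, we have $k<j\le2k$ and
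\[
R^{1/j}\le q^{1-(a-i)/j}\le q^{1-(a-i)/2k}.
\]
Moreover $\sum_{0\le i<c}(a-i)\ge\int_0^c(a-t)\,dt\ge ac/2$. Bounding the remaining factors by $q$, we see that the product in Theorem \ref{thrm:Main} is at most
\[
q^{m-ac/4k}=TN^{-1-\delta}.
\]
This gives the result.

\subsection{Proof of Corollary \ref{crllry:Moments}}

We have $\log A\le1-2/r<1/2$, so $n\le2k$. Theorem \ref{thrm:Main} and \eqref{eq:Harmonic} give $RV^2\le n^{O(n)}N^2R^{1-2/r}$, and hence
\[
RV^r\le n^{O(n)}N^r.
\]
We sum this over dyadic $V\in[1,N]$. The points with $|D(x)|<1$ contribute at most $T\le N^r$, and the result follows.

\begin{rmk}
The gap between Corollary \ref{crllry:Moments} and Conjecture \ref{cnjctr:Montgomery} comes from the transversality requirement in Proposition \ref{prpstn:Variety}. If each factor $R^{1/j}$ could be replaced by $R^{1/n}$, the same argument would reach $T=N^{r/2}$. The obstruction is that $W$ may contain many points on a translate of a subspace of $U_f$ for most $f$ at once. Removing it seems to need a version of Theorem \ref{thrm:Sieve} which admits non-transverse points, weighted by the degree and dimension of $\PP(U_\xi)\cap Z_\infty$.
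\end{rmk}

\end{document}
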